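\documentclass[10pt, a4paper]{article}

\usepackage{amssymb, amsmath, amsthm}
\numberwithin{equation}{section}

\title{Sharp maximal estimates for the multi-time Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\mc{\mathcal}
\def\bR{{\bf R}}
\def\bK{{\bf K}}
\def\beq{\begin{equation}}
\def\endeq{\end{equation}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\begin{document}

\maketitle

\begin{abstract}
We solve Carleson's pointwise convergence problem, up to the endpoint, for the free Schr\"odinger equation on $\R^{d_1}\times\dots\times\R^{d_m}$ with an independent time for each factor.
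\end{abstract}

\section{Introduction}

For positive integers $d_1,\ldots,d_m$ with sum $D$, write the points of $\R^D$ as $x=(x_1,\ldots,x_m)$ with $x_j\in\R^{d_j}$. For $t\in\R^m$ define
\beq\label{prop}
U_tf(x)=\int_{\R^D}\widehat f(\xi)\,e(x\cdot\xi+t_1|\xi_1|^2+\dots+t_m|\xi_m|^2)\,d\xi,
\endeq
where $e(a)=e^{2\pi ia}$. The function $u=U_tf$ solves the system
$$2\pi i\,\partial_{t_j}u=\Delta_{x_j}u,\qquad 1\le j\le m,$$
which describes $m$ free particles, each with its own time \cite{LPT}. We ask how many derivatives $f$ needs in order for $U_tf$ to converge to $f$ almost everywhere, when $t\to0$ with no relation between its coordinates. Our main result shows that the threshold is
$$s_*=\sum_{j=1}^m\frac{d_j}{2(d_j+1)}.$$

\begin{thm}\label{main}
(a) Assume $s_j>\frac{d_j}{2(d_j+1)}$ for each $j$. Then for each Schwartz function $f$
\beq\label{max}
\Big\|\sup_{t\in[0,1]^m}|U_tf|\Big\|_{L^2([-1,1]^D)}\lesssim\Big\|\prod_{j=1}^m(1+|\xi_j|)^{s_j}\widehat f(\xi)\Big\|_{2}.
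\endeq
In particular, if $f\in H^s(\R^D)$ with $s>s_*$, then $\lim_{t\to0}U_tf(x)=f(x)$ for almost every $x$.

(b) If $0\le s<s_*$, there are $f\in H^s(\R^D)$ and a sequence $t^{(k)}\to0$ in $(0,1)^m$ such that $U_{t^{(k)}}f(x)$ is unbounded for all $x$ in a set of positive measure.
\end{thm}

The limit in (a) refers to the version of $U_tf(x)$ that is continuous in $t\in[0,1]^m$ for almost every $x$. Its existence and the convergence both follow from \eqref{max} by density and translation invariance. We leave the endpoint $s=s_*$ open.
\medskip

The case $m=1$ is the problem of Carleson \cite{Ca}. On the line it was settled in \cite{Ca} and \cite{DK}. In $\R^d$, Sj\"olin \cite{Sj} and Vega \cite{Ve} proved convergence for $s>\frac12$, and Bourgain \cite{Bo} showed that $s\ge\frac d{2(d+1)}$ is necessary. Convergence above this exponent is due to Du, Guth and Li \cite{DGL} for $d=2$, and to Du and Zhang \cite{DZ} in general. The endpoint is the subject of the recent preprints \cite{OA}.

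Several times were considered by Sj\"olin and Soria \cite{SS} in the case $d_1=\dots=d_m=1$. There the exponent $\frac14$ comes from a pointwise bound for a kernel, and such bounds multiply. As far as we know, the threshold had not been determined in any case with $m\ge2$ and some $d_j\ge2$. One may use \cite{DZ} in one factor and local smoothing in the others, but this spends half a derivative on each of the latter. For $m$ particles in $\R^3$ it requires $s>\frac m2-\frac18$, while $s_*=\frac{3m}8$.

The theorem of Du and Zhang cannot simply be iterated, because the optimal time $t_j$ depends on all of $x$, not just on $x_j$. This phenomenon is familiar from Fefferman's example for rectangular Fourier sums \cite{Fe}. In Section \ref{s:ex} we will see that the formal tensor product of the Du--Zhang estimate with a Strichartz estimate fails by a power.
\medskip

Theorem \ref{main}(a) is a consequence of the following weighted inequality for a manifold of codimension $m$. For $m=1$ it is a form of the fractal $L^2$ estimate from \cite{DZ}.

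\begin{thm}\label{frac}
For $1\le j\le m$ let $S_j\subset\R^{d_j+1}$ be a smooth compact hypersurface, possibly with boundary, with definite second fundamental form. Let $0<\alpha_j\le d_j+1$ and $R_j\ge1$. Let $\mu$ be a measure on $\prod_j\R^{d_j+1}$ such that
\beq\label{frost}
\mu(B_1\times\dots\times B_m)\le r_1^{\alpha_1}\cdots r_m^{\alpha_m}
\endeq
for all balls $B_j$ with radii $1\le r_j\le R_j$. If $\widehat F$ is supported in the product of the $O(R_j^{-1})$-neighborhoods of the $S_j$, then for each $\epsilon>0$
$$\int|F|^2d\mu\lesssim_\epsilon\prod_{j=1}^mR_j^{\frac{\alpha_j}{d_j+1}-1+\epsilon}\,\|F\|_2^2.$$
\end{thm}

Here is a second application.

\begin{cor}\label{sph}
Let $\mu$ be supported in the unit ball of $\prod_j\R^{d_j+1}$ and satisfy \eqref{frost} for all radii $r_j>0$. Then for all $R_j\ge1$
$$\int_{\mathbb S^{d_1}\times\dots\times\mathbb S^{d_m}}|\widehat\mu(R_1\vartheta_1,\ldots,R_m\vartheta_m)|^2d\vartheta\lesssim_\epsilon\prod_{j=1}^mR_j^{-\frac{d_j\alpha_j}{d_j+1}+\epsilon}.$$
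\end{cor}

Averages over products of spheres occur in the multiparameter Falconer problem \cite{HIR}, for which Du, Ou and Zhang \cite{DOZ} proved a multiparameter refined decoupling. Weighted $L^2$ estimates for general quadratic manifolds are studied in \cite{CLMP}. In these papers the basic hypothesis concerns the measure of balls. We will make use of \eqref{frost} for unrelated radii.
\medskip

Like the argument in \cite{DZ}, our proof rests on the Bourgain--Guth dichotomy \cite{BG} between transverse caps and caps clustered near a hypersurface. The latter are handled by lower dimensional decoupling and rescaling. Two new difficulties appear in products.

The first is that a set of caps may be transverse in each factor without being transverse in the product. The diagonal is an example. We therefore examine the factors one after another, at scales $K_1\ll K_2\ll\dots$, so that the progress made in one factor pays for separating the caps in the previous ones.

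The second comes from unequal dimensions. Lower dimensional decoupling in $\R^{d+1}$ replaces the weight by its $L^{(d+1)/2}$ averages, and averages with different exponents do not commute. We get around this by finishing with the factors of least dimension $d$ before touching the others. The clustered caps are selected in terms of the weight, rather than the function. For the remaining caps we use a full decoupling instead of a multilinear restriction estimate. This produces $L^{(d+2)/2}$ averages, which are acceptable in each larger dimension $d'$, since $\frac{d+2}2\le\frac{d'+1}2$.

The only deep results we assume are the $l^2$ decoupling theorem \cite{BD} and the multilinear Kakeya inequality \cite{BCT}, \cite{Gu}. Section \ref{s:red} reformulates Theorem \ref{frac}. Sections \ref{s:tr} and \ref{s:dec} contain the geometric and the analytic tools, which are combined in Section \ref{s:rec}. The upper bounds are completed in Section \ref{s:it}, and Theorem \ref{main}(b) is proved in Section \ref{s:ex}.

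\section{Weights and rescaling}\label{s:red}

Fix $\Lambda\ge1$. A {\em phase} on $\R^d$ is a $C^3$ function $\phi:\R^d\to\R$ with
$$\phi(0)=0,\quad\nabla\phi(0)=0,\quad\Lambda^{-1}I\le\nabla^2\phi\le\Lambda I,\quad|\nabla^3\phi|\le\Lambda.$$
Implicit constants and the exponents $C$ may depend on $\Lambda$ and on the dimensions, but not on the phases. Let
$$\mc N_\phi(R)=\{(\xi,\lambda):\ \xi\in[-\tfrac12,\tfrac12)^d,\ |\lambda-\phi(\xi)|\le R^{-1}\}.$$
If $K$ is a power of two, $\mc C(K)$ is the partition of $[-\frac12,\frac12)^d$ into cubes of side $K^{-1}$, which we call caps. For a cap $\tau$ we define $F_\tau$ by $\widehat{F_\tau}(\xi,\lambda)=1_\tau(\xi)\widehat F(\xi,\lambda)$. If $\tau\in\mc C(K)$ has center $c$, put
$$A_\tau(x,t)=\Big(\frac{x+t\nabla\phi(c)}K,\frac t{K^2}\Big),\qquad\phi_\tau(\eta)=K^2\Big(\phi(c+\frac\eta K)-\phi(c)-\nabla\phi(c)\cdot\frac\eta K\Big).$$
Then $\phi_\tau$ is again a phase. If $\widehat F$ is supported in $\mc N_\phi(R)$, a change of variables gives
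\beq\label{resc}
F_\tau(x,t)=e(x\cdot c+t\phi(c))\,G(A_\tau(x,t)),
\endeq
with $\widehat G$ supported in $\mc N_{\phi_\tau}(R/K^2)$.

For $E\ge d+2$ let $\omega^E$ be the probability density on $\R^{d+1}$ proportional to $(1+|z|)^{-E}$, and let $\omega^E_\tau=|\det A_\tau|\,\omega^E\circ A_\tau$. We drop the superscript when $E=d+2$.
\medskip

We return to the product, with points $z=(z_1,\ldots,z_m)$, $z_j=(x_j,t_j)\in\R^{d_j+1}$. Let $\bR=(R_1,\ldots,R_m)$ consist of powers of four. A {\em box} is a product $B$ of dyadic cubes $B_j\subset\R^{d_j+1}$ with sides $1\le r_j\le R_j$, and we write $|B|_\alpha=\prod r_j^{\alpha_j}$. A {\em weight} is a bounded measurable function $w\ge0$. For $q\ge1$ define
$$[w]_q=\sup_{B}\Big(\frac1{|B|_\alpha}\int_Bw^q\Big)^{1/q}.$$
A {\em step weight} is one that is constant on dyadic unit cubes. Such a weight satisfies $w\le[w]_q$, and therefore
\beq\label{mono}
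[w]_{\tilde q}\le[w]_q\quad\text{for }\tilde q\ge q.
\endeq
From now on
$$d=\min_jd_j,\qquad q=\frac{d+1}2,\qquad\beta_j=1-\frac{\alpha_j}{d_j+1}.$$
Let $\mc W(\bR)$ be the smallest constant such that
\beq\label{defW}
\int|F|^2w\le\mc W(\bR)\,[w]_q\prod_{j=1}^mR_j^{-\beta_j}\,\|F\|_2^2
\endeq
for all weights $w$, all phases $\phi_j$ and all $F$ with $\widehat F$ supported in $\prod_j\mc N_{\phi_j}(R_j)$.

\begin{thm}\label{model}
If $R_j\le N$ for all $j$, then $\mc W(\bR)\lesssim_\epsilon N^\epsilon$.
\end{thm}

Given a measure $\mu$, let $w_\mu$ be equal to $\mu(\Delta)$ on each dyadic unit cube $\Delta$. Sobolev's inequality on these cubes gives
\beq\label{sob}
\int|F|^2d\mu\lesssim\sum_{|\gamma|\le D+m}\int|\partial^\gamma F|^2w_\mu.
\endeq
Differentiation does not enlarge the Fourier support, and $\|\partial^\gamma F\|_2\lesssim\|F\|_2$. If $d\mu=w\,dz$, then $[w_\mu]_q\le[w]_q$ by Jensen's inequality. Thus, at the cost of a constant factor, it suffices to test \eqref{defW} on step weights. In particular $\mc W(\bR)$ is finite.

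Theorem \ref{model} implies Theorem \ref{frac}. Indeed, we may take each $R_j$ to be a power of four. After a rigid motion and a parabolic dilation, a small piece of $S_j$ is the graph of a function that is $C^3$ close to a positive definite quadratic form, and a cutoff turns this function into a phase. So the neighborhood of $S_j$ is covered by $O(1)$ affine images, of bounded distortion, of sets $\mc N_\phi(R_j)$. Split $F$ accordingly, change variables and use \eqref{sob}. By \eqref{frost} and \eqref{mono} we have $[w_\mu]_q\le[w_\mu]_1\lesssim1$.
\medskip

The exponent $q$ is chosen to make rescaling lossless. We write $*_j$ for convolution in $z_j$.

\begin{lem}\label{l:resc}
Assume $d_j=d$, $K^2\le R_j$ and $\tau\in\mc C(K)$. Let $F$ be as in \eqref{defW}, with $\widehat F$ supported in $\{\xi_j\in\tau\}$. Then
$$\int|F|^2(w^q*_j\omega_\tau)^{1/q}\lesssim\mc W(R_1,\ldots,R_j/K^2,\ldots,R_m)\,[w]_q\prod_{i=1}^mR_i^{-\beta_i}\,\|F\|_2^2.$$
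\end{lem}
\begin{proof}
Let $\tilde w=(w^q*_j\omega_\tau)^{1/q}\circ A_\tau^{-1}$, where $A_\tau$ acts on $z_j$. Let $B$ be a box with $r_j\le R_j/K^2$. Each translate of $A_\tau^{-1}B_j$ is covered by $O(K)$ dyadic cubes of side $Kr_j$. Since $\det A_\tau=K^{-d-2}$,
$$\int_B\tilde w^q\lesssim K^{-d-2}K^{1+\alpha_j}|B|_\alpha[w]_q^q=K^{-2q\beta_j}|B|_\alpha[w]_q^q.$$
So $[\tilde w]_q\lesssim K^{-2\beta_j}[w]_q$ at the new scales. Now use \eqref{resc}, \eqref{defW} and the identity $K^{-2\beta_j}(R_j/K^2)^{-\beta_j}=R_j^{-\beta_j}$.
\end{proof}

\section{Transversality in products}\label{s:tr}

We begin with one phase $\phi$ on $\R^d$. Caps $\tau^0,\ldots,\tau^d\in\mc C(K)$ are {\em transverse} if
$$|\det(\nabla\phi(\xi^1)-\nabla\phi(\xi^0),\ldots,\nabla\phi(\xi^d)-\nabla\phi(\xi^0))|\ge K^{-d}$$
for all $\xi^i\in\tau^i$. A family $\mc F\subset\mc C(K)$ is {\em flat} if there are a unit vector $v\in\R^d$ and $c\in\R$ such that
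\beq\label{flat}
|v\cdot\nabla\phi(\xi)-c|\le C_0K^{-1}\quad\text{whenever }\xi\in\tau\in\mc F.
\endeq
We fix $C_0$ so that the following observation from \cite{BG} holds.

\begin{lem}\label{l:flat}
If $C_0$ is large enough, each family with no transverse tuple is flat.
\end{lem}
\begin{proof}
Consider the values of $\nabla\phi$ at the centers of the caps. Pick one of them, $p_0$, and let $p_i$ be one that is farthest from the affine span of $p_0,\ldots,p_{i-1}$. The distances satisfy $h_1\ge\dots\ge h_d$. If $h_d\le C_1/K$, all the values lie within $C_1/K$ of a hyperplane, and \eqref{flat} follows.

Otherwise, in the Gram--Schmidt basis, the matrix with columns $p_i-p_0$ equals ${\rm diag}(h_1,\ldots,h_d)V$, where $V$ is unitriangular with entries bounded by $1$. Its least singular value is $\gtrsim C_1/K$. If $C_1$ is large, this singular value remains at least $1/K$ when the $p_i$ are moved by $O(1/K)$. This yields a transverse tuple.
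\end{proof}

For the rest of this section we consider $n$ factors of the same dimension $d$, with phases $\phi_j$, scales $R_j$ and powers of two $K_j$. Put $\bK=K_1\cdots K_n$.

A {\em string} of length $j$, $0\le j\le n$, is an element of $\mc C(K_1)\times\dots\times\mc C(K_j)$. Strings of length $n$ are called {\em labels}, and there are $\bK^d$ of them. A {\em cell} is a product $Q=Q_1\times\dots\times Q_n$ of dyadic cubes of sides $R_j^{1/2}$. A {\em plate} with label $\tau=(\tau_1,\ldots,\tau_n)$ is a product $T=T_1\times\dots\times T_n$, where $T_j$ is a translate of the tube
$$\{(x,t):\ x+t\nabla\phi_j(\xi_j)\in[0,R_j^{1/2}]^d,\ 0\le t\le R_j\}$$
for some $\xi_j\in\tau_j$.

\begin{defi}
Let $\mc B$ be a set of labels. A label is $\mc B$-broad if it belongs to $\mc B$. A string $\sigma$ of length $j<n$ is $\mc B$-broad if there are caps $\tau^0,\ldots,\tau^d\in\mc C(K_{j+1})$, transverse for $\phi_{j+1}$, such that each $(\sigma,\tau^i)$ is $\mc B$-broad. The set $\mc B$ is broad if the empty string is $\mc B$-broad, and narrow otherwise.
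\end{defi}

We use the multilinear Kakeya inequality of Bennett, Carbery and Tao \cite{BCT} in the endpoint form due to Guth \cite{Gu}. Let $\mathbb L_0,\ldots,\mathbb L_d$ be finite families of cylinders of radius one in $\R^{d+1}$. Assume that any unit directions, one from each family, have determinant at least $\theta$ in absolute value. Then
\beq\label{kak}
\int_{\R^{d+1}}\prod_{i=0}^d\Big(\sum_{L\in\mathbb L_i}1_L\Big)^{1/d}\lesssim\theta^{-1/d}\prod_{i=0}^d(\#\mathbb L_i)^{1/d}.
\endeq

\begin{lem}\label{l:kak}
Let $\T$ be a finite family of labeled plates, repetitions allowed. Let $\mc B_\T(Q)$ be the set of labels of those plates in $\T$ that meet $Q$. The number of cells $Q$ for which $\mc B_\T(Q)$ is broad is $\lesssim\bK^C(\#\T)^{\frac{d+1}d}$.
\end{lem}
\begin{proof}
We use induction on $n$. When $n=0$ there is one cell, and it is counted only if $\T$ is nonempty.

Let $n\ge1$ and write $Q=Q_1\times Q'$. Let $a_{\tau_1}(Q_1)$ be the number of $T\in\T$ such that $T_1$ meets $Q_1$ and the label of $T$ starts with $\tau_1$. Apply the induction hypothesis to the last $n-1$ factors of these plates. It shows that the string $(\tau_1)$ is $\mc B_\T(Q_1\times Q')$-broad for $\lesssim\bK^Ca_{\tau_1}(Q_1)^{(d+1)/d}$ choices of $Q'$. The number we want is therefore
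$$\lesssim\bK^C\sum_{\substack{\tau^0,\ldots,\tau^d\\ \text{transverse}}}\sum_{Q_1}\min_ia_{\tau^i}(Q_1)^{\frac{d+1}d}\le\bK^C\sum_{\substack{\tau^0,\ldots,\tau^d\\ \text{transverse}}}\sum_{Q_1}\prod_{i=0}^da_{\tau^i}(Q_1)^{1/d}.$$
The cubes $Q_1$ that meet $T_1$ lie in a cylinder of radius $O(R_1^{1/2})$ and direction $(-\nabla\phi_1(\xi_1),1)$. By \eqref{kak} with $\theta\sim K_1^{-d}$, each sum over $Q_1$ is $\lesssim K_1(\#\T)^{(d+1)/d}$. There are at most $K_1^{d(d+1)}$ tuples.
\end{proof}

The next proposition says that after a narrow set of labels is discarded at each cell, every plate becomes light. It is in the spirit of the dual forms of \eqref{kak} in \cite{Gu} and \cite{CV}.

\begin{prop}\label{p:light}
Let $\nu\ge0$ be a finitely supported function on cells, with $\nu\le a$ and $\sum_Q\nu(Q)\le b$. One can assign to each cell $Q$ a narrow set $\mc B(Q)$ so that, for each label $\tau$ and each plate $T$ with label $\tau$,
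\beq\label{light}
\sum_{\substack{Q\cap T\ne\emptyset\\ \tau\notin\mc B(Q)}}\nu(Q)\lesssim\bK^Ca^{\frac d{d+1}}b^{\frac1{d+1}}.
\endeq
\end{prop}
\begin{proof}
Cells outside the support of $\nu$ receive the empty set. Let
$$h=C_1\bK^{C_1}a^{\frac d{d+1}}b^{\frac1{d+1}}$$
with $C_1$ large. For each label $\tau$, select plates with that label one at a time. A plate may be selected if the cells that meet it, but meet none of the earlier plates with label $\tau$, have total mass greater than $h$. We stop when there is no such plate. At most $b/h$ plates are selected for each label.

Let $\T$ be the family of all selected plates. By Lemma \ref{l:kak}, the cells with $\mc B_\T(Q)$ broad have total mass at most
$$Ca\bK^C(\bK^db/h)^{\frac{d+1}d}\le b/2.$$
For the other cells in the support set $\mc B(Q)=\mc B_\T(Q)$. If such a cell occurs in \eqref{light}, it meets no selected plate with label $\tau$. By the stopping rule, these cells contribute at most $h$.

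Repeat the construction for the restriction of $\nu$ to the unassigned cells, with $b/2$ in place of $b$, and so on. The support is exhausted after finitely many rounds. The contributions to \eqref{light} add up to at most $h\sum_{k\ge0}2^{-k/(d+1)}$.
\end{proof}

\section{Weighted decouplings}\label{s:dec}

In this section there is a single phase $\phi$ on $\R^d$, and $\widehat F$ is supported in $\mc N_\phi(K^2)$.

We recall the theorem of Bourgain and Demeter (Theorem 1.1 and Section 7 of \cite{BD}). Let $\psi$ be a phase on $\R^k$, $k\ge1$. Let $\Theta_i$ be balls of radius $O(K^{-1})$ in a fixed bounded set, such that each ball of radius $K^{-1}$ meets $O(1)$ of them. If $\widehat{G_i}$ is supported in $\{\eta\in\Theta_i,\ |\lambda-\psi(\eta)|\lesssim K^{-2}\}$, then
\beq\label{bd}
\Big\|\sum_iG_i\Big\|_p\lesssim_\epsilon K^\epsilon\Big(\sum_i\|G_i\|_p^2\Big)^{1/2},\qquad p=\frac{2(k+2)}k.
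\endeq
A flat family lies within $O(K^{-2})$ of a nondegenerate cylinder, and so it decouples with the exponent of the dimension below. We use this cylinder approximation in the manner of \cite{BD} and of Section 4 of \cite{DGS}.

\begin{lem}\label{l:dec}
Assume that either $\mc F=\mc C(K)$ and $p=\frac{2(d+2)}d$, or that $d\ge2$, $\mc F$ is flat and $p=\frac{2(d+1)}{d-1}$. Let $\kappa(z)=K^{-2(d+1)}\omega^E(z/K^2)$. Then at each point
$$\Big(\big|\sum_{\tau\in\mc F}F_\tau\big|^p*\kappa\Big)^{2/p}\lesssim_{\epsilon,E}K^\epsilon\sum_{\tau\in\mc F}(|F_\tau|^p*\kappa)^{2/p}.$$
The same holds if $C_0$ in \eqref{flat} is replaced by any other constant.
\end{lem}
\begin{proof}
Let $\chi$ be a nonzero Schwartz function with $\widehat\chi$ supported in the unit ball. It suffices to prove the unweighted $l^2$ decoupling for the functions $F_\tau\chi((\cdot-z)/K^2)$, uniformly in $z$. Indeed, we may then take $L^p$ norms in $z$ with respect to a translate of $\kappa$, and use Minkowski's inequality together with $|\chi|^p*\omega^E\sim\omega^E$. The multiplication enlarges the Fourier supports by only $K^{-2}$. So the first case follows from \eqref{bd}.

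In the second case rotate so that $v=(0,\ldots,0,1)$, and write $\xi=(\eta,\xi_d)$. We may assume $\mc F\ne\emptyset$, so that $c=O(1)$. Let
$$\psi(\eta)=\min_{s\in\R}\,(\phi(\eta,s)-cs).$$
The minimum is attained at the solution $s(\eta)$ of $\partial_d\phi(\eta,s)=c$, whose first and second derivatives are bounded. The Hessian of $\psi$ is a Schur complement of that of $\phi$. Hence $\psi$ is, up to an affine function, a phase on $\R^{d-1}$ with a larger value of $\Lambda$.

By \eqref{flat} we have $|\xi_d-s(\eta)|\lesssim K^{-1}$ on the Fourier supports. Taylor's formula at the minimum shows that there
$$\lambda-c\xi_d=\psi(\eta)+O(K^{-2}).$$
Since $s$ is Lipschitz, each ball of radius $K^{-1}$ in $\R^{d-1}$ meets the projections of only $O(1)$ caps in $\mc F$. After a shear, apply \eqref{bd} with $k=d-1$ for each fixed $x_d$, and finish with Minkowski's inequality.
\end{proof}

The first case of the next proposition is a form of an inequality of Carbery, Iliopoulou and Wang \cite{CIW}. We give a proof that covers both cases.

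\begin{prop}\label{p:wdec}
Assume that either $\mc F=\mc C(K)$ and $r=\frac{d+2}2$, or that $\mc F$ is flat and $r=\frac{d+1}2$. Then for each weight $w$ on $\R^{d+1}$
$$\int\big|\sum_{\tau\in\mc F}F_\tau\big|^2w\lesssim_{\epsilon,E}K^\epsilon\sum_{\tau\in\mc F}\int|F_\tau|^2(w^r*\omega^E_\tau)^{1/r}.$$
\end{prop}
\begin{proof}
The function $G$ in \eqref{resc} has Fourier support in a fixed ball, so it is reproduced by convolution with a Schwartz function. By Cauchy--Schwarz,
\beq\label{lc}
|F_\tau(z-z')|^2\lesssim(1+|A_\tau z'|)^E\,(|F_\tau|^2*\omega_\tau^E)(z).
\endeq
If $d=1$ and $\mc F$ is flat, then $\#\mc F\lesssim1$ and $r=1$, so \eqref{lc} with $z'=0$ suffices. In all other cases let $p$ be as in Lemma \ref{l:dec}. Note that $p\le6$ and $\frac2p+\frac1r=1$. For each probability density $\kappa$ and all $g,h\ge0$, H\"older's inequality gives
\beq\label{hold}
\int g^{2/p}h^{1/r}\le\int(g*\kappa)^{2/p}(h*\kappa)^{1/r}.
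\endeq

We may assume $F=\sum_{\tau\in\mc F}F_\tau$. Let $E'=3E+d+2$, and let $L$ be a large power of two. For a cap $\sigma$ put $\kappa_\sigma(z)=L^{-2(d+1)}\omega_\sigma^{E'}(z/L^2)$, and define
$$I(M)=\sum_{\sigma\in\mc C(M)}\int(|F_\sigma|^p*\kappa_\sigma)^{2/p}(w^r*\kappa_\sigma)^{1/r}.$$
Write $K=M_0L^k$ with $1\le M_0<L$. By Cauchy--Schwarz and \eqref{hold}, $\int|F|^2w\le L^dI(M_0)$. We claim that
\beq\label{onestep}
I(M)\le C_{\epsilon,E}L^\epsilon I(ML)\quad\text{if }ML\le K.
\endeq

Fix $\sigma\in\mc C(M)$ and rescale it using \eqref{resc}. The new Fourier support lies in $\mc N_{\phi_\sigma}(L^2)$. If $\mc F$ is flat, the caps $\sigma'\in\mc C(ML)$ inside $\sigma$ that contain a member of $\mc F$ become a flat family in $\mc C(L)$, with constant $C_0+\Lambda\sqrt d$. So in both cases Lemma \ref{l:dec} gives
$$(|F_\sigma|^p*\kappa_\sigma)^{2/p}\lesssim L^\epsilon\sum_{\sigma'\subset\sigma}(|F_{\sigma'}|^p*\kappa_\sigma)^{2/p}.$$
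Insert this in $I(M)$ and use \eqref{hold} with $\kappa_{\sigma'}$. To get \eqref{onestep} it remains to check that $\kappa_\sigma*\kappa_{\sigma'}\lesssim\kappa_{\sigma'}$, uniformly in $L$. The map $A_{\sigma'}A_\sigma^{-1}$ has norm $O(L^{-1})$ and determinant $L^{-d-2}$. It therefore pushes $\omega^{E'}$ forward to a probability density that is $O(|z|^{-E'})$. The convolution of such a density with $\omega^{E'}$ is $O(\omega^{E'})$, as required.

Finally, $\kappa_\tau\le L^{2E'}\omega_\tau^{E'}$, and \eqref{lc} implies $(|F_\tau|^p*\omega^{E'}_\tau)^{2/p}\lesssim|F_\tau|^2*\omega_\tau^E$. Move the last convolution onto the weight, and use Jensen's inequality and $\omega^{E'}*\omega^E\lesssim\omega^E$. This gives
$$I(K)\lesssim_{L,E}\sum_{\tau\in\mc F}\int|F_\tau|^2(w^r*\omega_\tau^E)^{1/r}.$$
Choose $L$ with $C_{\epsilon,E}\le L^\epsilon$. Then the $k$ applications of \eqref{onestep} cost at most $K^{2\epsilon}$.
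\end{proof}

We will need to let the flat family vary in space.

\begin{cor}\label{c:var}
Tile $\R^{d+1}$ with congruent cubes $P$ of side at least $K^2$, and let $\mc F(P)$ be flat families. Then, with $q=\frac{d+1}2$,
$$\sum_P\int_P\big|\sum_{\tau\in\mc F(P)}F_\tau\big|^2w\lesssim_\epsilon K^\epsilon\sum_{\tau\in\mc C(K)}\int|F_\tau|^2(w^q*\omega_\tau)^{1/q}.$$
\end{cor}
\begin{proof}
Apply Proposition \ref{p:wdec} to each $w1_P$ with $E=(q+1)(d+2)$. Since $|A_\tau z|\gtrsim K^{-2}|z|$,
$$((w^q1_P)*\omega_\tau^E)^{1/q}(z)\lesssim(1+K^{-2}{\rm dist}(z,P))^{-d-2}\,(w^q*\omega_\tau)^{1/q}(z).$$
The first factor on the right has a bounded sum over $P$.
\end{proof}

\section{A recursive inequality}\label{s:rec}

We prove Theorem \ref{model} by induction on $m$, and assume from now on that it holds for fewer than $m$ factors. With no factors, functions and weights are just numbers and there is nothing to prove.

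Order the factors so that $d_1=\dots=d_n=d$ and $d_j>d$ for $j>n$. Write $z=(z',y)$, where $z'=(z_1,\ldots,z_n)$. Cells and plates live in the $z'$ space, and a $y$-box is a box for the remaining factors. If $n=m$ there is a single, trivial, $y$-box, with $|B|_\alpha=1$. Put
$$\bar q=\frac{d+2}2.$$

\begin{prop}\label{p:rec}
Let $N\ge2$ and $R_j\le N$ for all $j$. Let $K_1,\ldots,K_n$ be powers of two with $K_j^4\le R_j$. Let $\bR^{(j)}$ be obtained from $\bR$ by replacing $R_j$ with $R_j/K_j^2$. Then for each $\epsilon>0$
$$\mc W(\bR)\lesssim_\epsilon N^\epsilon\Big[\bK^C+\sum_{j=1}^n(K_1\cdots K_{j-1})^d\,\mc W(\bR^{(j)})\Big].$$
\end{prop}
\begin{proof}
Let $F$ be as in \eqref{defW}, and let $w$ be a step weight with $[w]_q=1$. In particular $w\le1$. For a string $\sigma=(\tau_1,\ldots,\tau_j)$, let $F_\sigma$ be the Fourier restriction of $F$ to $\xi_1\in\tau_1,\ldots,\xi_j\in\tau_j$.
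\medskip

{\bf Step 1: The narrow sets.} For each $y$-box $B$ and each cell $Q$ let
$$\nu_B(Q)=\frac1{|B|_\alpha}\int_{Q\times B}w^q.$$
Then $\nu_B\le a:=\prod_{j\le n}R_j^{\alpha_j/2}$. If $\Omega$ is a product of dyadic cubes of sides $R_1,\ldots,R_n$, the cells in $\Omega$ have total mass at most $a^2$. Apply Proposition \ref{p:light} inside each $\Omega$, and note that a plate meets $O(1)$ of the sets $\Omega$. We obtain narrow sets $\mc B_B(Q)$ such that
\beq\label{light2}
\sum_{\substack{Q\cap T\ne\emptyset\\ \tau\notin\mc B_B(Q)}}\nu_B(Q)\lesssim\bK^Ca^{\frac{d+2}{d+1}}=\bK^C|T|\prod_{j\le n}R_j^{-\bar q\beta_j}
\endeq
for each plate $T$ with label $\tau$. Here we used $|T|=\prod_{j\le n}R_j^{\bar q}$.
\medskip

{\bf Step 2: The decomposition of $F$.} There are $J\lesssim(\log N)^m$ possible tuples of side lengths for a $y$-box. Enumerate them. For $z=(z',y)$ and $1\le k\le J$ put $\mc B_k(z)=\mc B_B(Q)$, where $Q$ is the cell containing $z'$ and $B$ is the $y$-box of the $k$-th shape containing $y$.

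Call a string {\em free at $z$} if none of its initial segments, itself included, is $\mc B_k(z)$-broad for any $k$. The empty string is free everywhere. If $\sigma$ has length $j-1<n$ and is free at $z$, let $\mc F_{\sigma,k}(z)$ consist of those $\tau_j\in\mc C(K_j)$ for which $k$ is the least index such that $(\sigma,\tau_j)$ is $\mc B_k(z)$-broad. Since $\sigma$ is not $\mc B_k(z)$-broad, this family has no transverse tuple. By Lemma \ref{l:flat} it is flat. If $\sigma$ is not free at $z$, put $\mc F_{\sigma,k}(z)=\emptyset$. Define
$$H_{\sigma,k}(z)=\sum_{\tau_j\in\mc F_{\sigma,k}(z)}F_{(\sigma,\tau_j)}(z),$$
and let $G_\tau$ be the set of points at which the label $\tau$ is free.

Group the labels that are not free according to their shortest initial segment that is not free. Writing $|\sigma|$ for the length of $\sigma$, we find
$$F=\sum_{j=1}^n\sum_{|\sigma|=j-1}\sum_{k=1}^JH_{\sigma,k}+\sum_{|\tau|=n}1_{G_\tau}F_\tau.$$
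By Cauchy--Schwarz,
\beq\label{split}
\int|F|^2w\lesssim J\sum_{j=1}^n(K_1\cdots K_{j-1})^d\sum_{|\sigma|=j-1}\sum_{k=1}^J\int|H_{\sigma,k}|^2w+\bK^d\sum_{|\tau|=n}\int_{G_\tau}|F_\tau|^2w.
\endeq
\medskip

{\bf Step 3: The flat terms.} Fix $j$, $\sigma$ and $k$, and freeze all variables except $z_j$. The family $\mc F_{\sigma,k}(z)$ is then constant on dyadic cubes of side $R_j^{1/2}\ge K_j^2$. Apply Corollary \ref{c:var}, integrate in the other variables, and then use Lemma \ref{l:resc}. This gives
\begin{align*}
\int|H_{\sigma,k}|^2w&\lesssim_\epsilon N^\epsilon\sum_{\tau_j\in\mc C(K_j)}\int|F_{(\sigma,\tau_j)}|^2(w^q*_j\omega_{\tau_j})^{1/q}\\
&\lesssim N^\epsilon\,\mc W(\bR^{(j)})\prod_{i=1}^mR_i^{-\beta_i}\,\|F_\sigma\|_2^2.
\end{align*}
We sum over $\sigma$ by orthogonality. The resulting factor $J^2$ is $O_\epsilon(N^\epsilon)$, so the first part of \eqref{split} has the required size.
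\medskip

{\bf Step 4: The free terms.} Fix a label $\tau$. Apply the first case of Proposition \ref{p:wdec} successively in $z_1,\ldots,z_n$, with $K=R_j^{1/2}$ in the variable $z_j$. The exponent is $\bar q$ each time, so
\beq\label{free}
\int_{G_\tau}|F_\tau|^2w\lesssim_\epsilon N^\epsilon\sum_\theta\int|F_\theta|^2u_\theta,\qquad u_\theta^{\bar q}=(w^{\bar q}1_{G_\tau})*_1\omega_{\theta_1}\cdots*_n\omega_{\theta_n}.
\endeq
The sum is over all $\theta=(\theta_1,\ldots,\theta_n)$ with $\theta_j\in\mc C(R_j^{1/2})$ and $\theta_j\subset\tau_j$.

Fix $\theta$ and $z'$. Then $u_\theta(z',\cdot)$ is a step weight in $y$. Let $B$ be a $y$-box. The kernel $\omega_{\theta_1}\otimes\dots\otimes\omega_{\theta_n}$ is at most a constant times an average of functions $|T|^{-1}1_T$, where the $T$ are translates of one plate with label $\tau$. Since $w^{\bar q}\le w^q$,
$$\int_Bu_\theta(z',y)^{\bar q}\,dy\lesssim\sup_T\frac1{|T|}\int_{(T\times B)\cap G_\tau}w^q,$$
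with the supremum taken over plates with label $\tau$. If $Q\times B$ meets $G_\tau$, then $\tau\notin\mc B_B(Q)$, by the definition of a free string. So \eqref{light2} applies, and yields
$$[u_\theta(z',\cdot)]_{\bar q}\lesssim\bK^C\prod_{j\le n}R_j^{-\beta_j}.$$

Now $\frac{d_j+1}2\ge\bar q$ for each $j>n$. By \eqref{mono} and Theorem \ref{model} for the last $m-n$ factors,
$$\int|F_\theta(z',y)|^2u_\theta(z',y)\,dy\lesssim_\epsilon N^\epsilon\bK^C\prod_{j=1}^mR_j^{-\beta_j}\int|F_\theta(z',y)|^2dy.$$
Integrate in $z'$, insert the result in \eqref{free}, and sum over $\theta$ and $\tau$ by orthogonality. This bounds the last part of \eqref{split}.
\end{proof}

\section{Proof of the upper bounds}\label{s:it}

\begin{proof}[Proof of Theorem \ref{model}]
Fix $0<\delta<\frac12$. We may assume that $N$ is large in terms of $\delta$. For $j\le n$ let $\delta_j=\delta^{n+1-j}$, and let $K_j$ be the power of two in $[N^{\delta_j},2N^{\delta_j})$. Then
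$$\bK\lesssim N^{2\delta},\qquad K_1\cdots K_{j-1}\lesssim K_j^{2\delta},\qquad N^{\delta^{n+1}}\le K_j^\delta.$$
The numbers $N$ and $K_j$ stay fixed, while $\bR$ ranges over the tuples with entries at most $N$. There are two cases.
\smallskip

Case 1. Assume $R_j<K_j^4$ for some $j\le n$. If $w$ is a step weight and $z_j$ is frozen, we get a step weight in the other variables whose $[\,\cdot\,]_q$ norm is at most $[w]_q$. By \eqref{mono} and the theorem for $m-1$ factors,
$$\mc W(\bR)\lesssim_\delta N^\delta R_j^{\beta_j}\lesssim N^{5\delta}.$$

Case 2. Assume $R_j\ge K_j^4$ for all $j\le n$. Proposition \ref{p:rec} with $\epsilon=\delta^{n+1}$ gives
\beq\label{rec2}
\mc W(\bR)\le C_\delta N^{C\delta}+C_\delta\sum_{j=1}^nK_j^{(2d+1)\delta}\,\mc W(\bR^{(j)}).
\endeq

Enlarge the constants so that $\mc W(\bR)\le C_\delta N^{C\delta}$ in Case 1. We claim that in both cases
$$\mc W(\bR)\le2C_\delta N^{C\delta}(R_1\cdots R_n)^{(d+1)\delta}.$$
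This follows from \eqref{rec2} by induction on $R_1\cdots R_n$, because for large $N$
$$C_\delta\sum_{j=1}^nK_j^{(2d+1)\delta}K_j^{-2(d+1)\delta}=C_\delta\sum_{j=1}^nK_j^{-\delta}\le\frac12.$$
Since $C$ does not depend on $\delta$, the theorem follows.
\end{proof}

This also proves Theorem \ref{frac}. In the next two proofs, $\chi_j$ is a Schwartz function on $\R^{d_j+1}$ with compactly supported Fourier transform and with $|\chi_j|\ge1$ on $[-1,1]^{d_j+1}$.

\begin{proof}[Proof of Theorem \ref{main}(a)]
Decompose $f$ dyadically in each $\xi_j$, and rescale $(x_j,t_j)$ by $(R_j,R_j^2)$ on the piece with $|\xi_j|\sim R_j$. After summing geometric series, \eqref{max} reduces to
\beq\label{dyad}
\int_{\prod[-R_j,R_j]^{d_j}}\sup_{0\le t_j\le R_j^2}|U_tg(x)|^2dx\lesssim_\epsilon\prod_{j=1}^mR_j^{\frac{d_j}{d_j+1}+\epsilon}\,\|g\|_2^2.
\endeq
Here $|\xi_j|\le1$ on the support of $\widehat g$, and also $|\xi_j|\ge\frac12$ there unless $R_j=1$.

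Let
$$F(z)=U_tg(x)\prod_{j=1}^m\chi_j(x_j/R_j,\,t_j/R_j^2).$$
Its Fourier transform is supported in a product of $O(R_j^{-1})$-neighborhoods of truncated paraboloids. Moreover
\beq\label{kato}
\|F\|_2^2\lesssim R_1\cdots R_m\|g\|_2^2.
\endeq
Since $g\mapsto F$ is a tensor product of operators between Hilbert spaces, it suffices to check \eqref{kato} for one factor. If $R=1$ it follows from Plancherel's theorem in $x$. If $R>1$ it is the usual local smoothing estimate. Split $g$ into $O(1)$ pieces, on each of which one coordinate of $\xi$ has constant sign and size $\sim1$. Fix the corresponding coordinate of $x$, use Plancherel's theorem in $t$ and the other coordinates, and then integrate in the fixed one.

Let $t(x)$ be any measurable choice of times with $0\le t_j(x)\le R_j^2$. Let $\mu$ be the image of Lebesgue measure on $\prod[-R_j,R_j]^{d_j}$ under $x\mapsto(x_j,t_j(x))_{j\le m}$. Projecting to the $x$ space shows that a constant multiple of $\mu$ satisfies \eqref{frost} with $\alpha_j=d_j$. Theorem \ref{frac} and \eqref{kato} now give \eqref{dyad}.
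\end{proof}

\begin{rem}
The same proof gives \eqref{max} when $|\xi_j|^2$ in \eqref{prop} is replaced by $|\xi_j|^{a_j}$ with $a_j>1$. The time scales become $R_j^{a_j}\ge R_j$, and the Hessian of $|\xi_j|^{a_j}$ is positive definite away from the origin. For $m=1$ this extension is due to Cho and Ko \cite{CK}.
\end{rem}

\begin{proof}[Proof of Corollary \ref{sph}]
Let $\tilde\mu$ be $\prod R_j^{\alpha_j}$ times the image of $\mu$ under the dilation $z_j\mapsto R_jz_j$. It satisfies \eqref{frost}. Take $g$ of norm one in $L^2(\prod\mathbb S^{d_j})$, and let $F=\widehat{g\,d\vartheta}\,\prod\chi_j(z_j/R_j)$. As in \eqref{kato}, we have $\|F\|_2^2\lesssim\prod R_j$. By Fubini, Cauchy--Schwarz and Theorem \ref{frac},
$$\Big|\int\widehat\mu(R_1\vartheta_1,\ldots,R_m\vartheta_m)g(\vartheta)\,d\vartheta\Big|^2\lesssim\prod_jR_j^{-\alpha_j}\int|F|^2d\tilde\mu\lesssim_\epsilon\prod_jR_j^{-\frac{d_j\alpha_j}{d_j+1}+\epsilon}.$$
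It remains to take the supremum over $g$.
\end{proof}

\section{Examples and a question}\label{s:ex}

In all the examples $\widehat f=1_\Sigma$ for some set $\Sigma$, and $c$ is a small constant. If the phase in \eqref{prop} is within $O(c)$ of a constant on $\Sigma$, modulo integers, then
\beq\label{coh}
|U_tf(x)|\ge\tfrac12|\Sigma|=\tfrac12|\Sigma|^{1/2}\|f\|_2.
\endeq

To prove Theorem \ref{main}(b) we need the known one-time lower bound at the same frequency in all factors. We therefore record a version of the examples of Bourgain \cite{Bo} and of Luc\`a and Rogers \cite{LR} that works at every scale. In this section $d$ is an arbitrary positive integer.

\begin{lem}\label{l:low}
Let $m=1$ and $d_1=d$. For each large $N$ there are a finite set $\mc T_N\subset(0,\frac1N)$ and a function $f_N$, with $\|f_N\|_2=1$ and frequencies $O(N)$, such that
$$\max_{t\in\mc T_N}|U_tf_N(x)|\gtrsim N^{\frac d{2(d+1)}}\quad\text{for all }x\in[-1,-\tfrac12]\times[-1,1]^{d-1}.$$
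\end{lem}
\begin{proof}
Let $L=\lfloor N^{\frac1{2(d+1)}}\rfloor$, $M=N/L$ and $\gamma=(L^{-1},\ldots,L^{-(d-1)})$. Put $v=M\gamma/2$ and
$$\Sigma=\{(N+\eta_0,\,v+M\ell+\eta'):\ |\eta_0|\le cN^{1/2},\ |\eta'|\le c,\ \ell\in\Z^{d-1},\ |\ell|\le cL\}.$$
Then $|\Sigma|\sim N^{1/2}L^{d-1}\sim N^{\frac d{d+1}}$. Let $\mc T_N=M^{-2}\Z\cap(0,\frac1N)$.

Fix $x=(x_0,x')$ and write $t=k/M^2$. The condition $|x_0+2Nt|\le2N^{-1/2}$ forces $0<t<\frac1N$, and holds for all $k$ in an interval of length $2N^{1/2}L^{-2}\ge2L^{d-1}$. We may thus prescribe the last $d-1$ digits of the integer $k$ in base $L$. Choose them so that
$$Mx'+k\gamma\in\Z^{d-1}+O(L^{-1}).$$
On $\Sigma$, the phase differs from its value at $(N,v)$ by
$$(x_0+2Nt)\eta_0+t\eta_0^2+(Mx'+k\gamma)\cdot\ell+k|\ell|^2+(x'+2tv+2tM\ell)\cdot\eta'+t|\eta'|^2.$$
Each term is within $O(c)$ of an integer, so \eqref{coh} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
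For large dyadic $N$ let $g_N$ be the tensor product of the functions from Lemma \ref{l:low} in dimensions $d_1,\ldots,d_m$. Take the product of the corresponding sets of times, and enumerate the union of these products over $N$ as a sequence $t^{(k)}$. This sequence tends to $0$. Let $\mc Mf=\sup_k|U_{t^{(k)}}f|$.

Suppose $\mc Mf$ is finite almost everywhere on $[-1,1]^D$ for each $f\in H^s$. By Banach's principle, $\mc Mf\to0$ in measure there as $f\to0$ in $H^s$. But $\|g_N\|_{H^s}\lesssim N^s$, while $\mc Mg_N\gtrsim N^{s_*}$ on a fixed set of positive measure. The functions $N^{-s_*}g_N$ give a contradiction.
\end{proof}

The exponent $s_*$ can also be reached by data that are far from being tensor products, with no arithmetic involved. Take $m=d+1$ particles in $\R^d$, so that $s_*=\frac d2$. Let $v_1,\ldots,v_{d+1}$ be affinely independent, and let
$$\Sigma=\{\xi:\ \xi_j=Nv_j+\eta+\eta_j,\ \ |\eta|\le N,\ \eta_1=0,\ |\eta_j|\le c\}.$$
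For each $x\in[-1,1]^D$ there are $t_j=O(1/N)$ with $\sum t_j=0$ and $\sum(x_j+2Nt_jv_j)=0$. For these times \eqref{coh} holds, with $|\Sigma|^{1/2}\sim N^{d/2}$. A translation in time makes all the $t_j$ positive.
\medskip

A similar example shows that maximal estimates of this kind do not multiply in general. Let $d\ge3$ and consider frequencies in the unit ball. By \cite{DZ}, the one-time propagator maps $L^2$ to $L^2_{|x|\le R}L^\infty_{|t|\le R}$ with norm $O(R^{\frac d{2(d+1)}+\epsilon})$. It maps $L^2$ to $L^2_tL^\infty_x$ with norm $O(1)$, since its kernel is $O((1+|t|)^{-d/2})$. Now take two particles and
$$\Sigma=\{|\xi_1|\le\tfrac12,\ |\xi_2-\xi_1|\le c/R\}.$$
Choosing $x_2=-x_1$ and $t_1=-t_2$ in \eqref{coh} gives
$$\Big\|\sup_{|t_1|\le R,\ x_2\in\R^d}|U_tf|\Big\|_{L^2(|x_1|\le R,\ |t_2|\le R)}\gtrsim R^{1/2}\|f\|_2.$$
This exceeds the product of the two norms by a power of $R$.
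\medskip

Our argument loses $N^\epsilon$ in the decouplings and in the choice of the scales $K_j$, so it says nothing about the critical space.

\begin{question}
Let $m\ge2$ and $\max_jd_j\ge2$. Does $U_tf$ converge to $f$ almost everywhere for each $f\in H^{s_*}(\R^D)$?
\end{question}

\end{document}
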